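\documentclass[11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\mk}{\mathfrak{m}}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\nf}{nf}

\begin{document}

\title[Central limit theorems without automata]{Central limit theorems for counting measures on acylindrically hyperbolic groups}
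\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a central limit theorem, with error $O(\log n/\sqrt n)$, for the displacement and the translation length of a uniformly random element of word length $n$. It holds for every acylindrically hyperbolic group, every finite generating set, and every nonelementary action on a hyperbolic space. No automatic structure is assumed. We also show that all these Cayley graphs have purely exponential growth. Applications include lengths of closed geodesics in hyperbolic manifolds and stretch factors of mapping classes.
\end{abstract}

\maketitle

\section{Introduction}

This paper proves a central limit theorem (CLT) for the counting measure on spheres in an arbitrary locally finite Cayley graph of an acylindrically hyperbolic group. Earlier theorems of this kind start from a finite automaton for word geodesics, which is not available in this generality. We replace it with a \emph{renewal structure}, which we construct for every finite generating set.

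\subsection*{Motivation}

Let a finitely generated group $G$ act on a hyperbolic space $X$, and choose $g$ uniformly among the elements of word length $n$. How is the displacement of $g$ distributed?

For word hyperbolic groups one can use Cannon's automaton \cite{Cannon}. In this way Calegari--Fujiwara \cite{CF} proved a CLT for bicombable functions, and Cantrell \cite{Can} proved one, with an error term, for convex cocompact actions on CAT$(-1)$ spaces. Gekhtman--Taylor--Tiozzo \cite[Theorem 1.1]{GTT} allowed \emph{any} nonelementary action, provided that the generating set admits a thick geodesic combing. They verified this hypothesis for hyperbolic groups, for groups hyperbolic relative to virtually abelian subgroups after enlarging the generating set, and for irreducible right-angled Artin and Coxeter groups with their standard generators. Cantrell--Sert \cite{CS} obtained a CLT with error $O(\log n/\sqrt n)$ for linear representations of hyperbolic groups. They asked for the widest class of groups in which such results hold for every generating set.

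Without a combing much less is known. Choi \cite{Choi1, Choi2} showed that pseudo-Anosov mapping classes, and more generally Morse elements of acylindrically hyperbolic groups, are generic in every Cayley graph. Ding--Yang \cite{DY2} proved exponential genericity, and a linear lower bound for the generic displacement in actions with WPD elements. These results do not give a law of large numbers. Even purely exponential growth is left open in \cite{DY1, DY2}, for mapping class groups in particular.

\subsection*{Main results}

Let $S$ be a finite symmetric generating set of $G$, let $\Vert g\Vert$ be the word length, and let $\nu_n$ be the uniform measure on $S_n=\{g:\Vert g\Vert=n\}$. Write $\mc N_\sigma$ for the centered Gaussian law of variance $\sigma^2$, with $\mc N_0$ the Dirac mass at $0$. We say that $\varphi\colon G\to\R$ \emph{satisfies the CLT with parameters $(\ell,\sigma)$} if the law of $(\varphi(g)-\ell n)/\sqrt n$ under $\nu_n$ converges to $\mc N_\sigma$ and, when $\sigma>0$,
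\[
\sup_{x\in\R}\left|\nu_n\left\{g : \frac{\varphi(g)-\ell n}{\sqrt n}\le x\right\}-\mc N_\sigma\big((-\infty,x]\big)\right| = O\left(\frac{\log n}{\sqrt n}\right).
\]

\begin{theorem}\label{T:main}
Suppose that $G$ is acylindrically hyperbolic and $S$ is any finite symmetric generating set, or that $(G,S)$ admits a thick geodesic combing. Let $G\curvearrowright X$ be a nonelementary isometric action on a geodesic hyperbolic space, and let $o\in X$. Then there are $\ell>0$ and $\sigma\ge0$ such that:
\begin{enumerate}
\item \textup{(Displacement)} $d_X(o,go)$ satisfies the CLT with parameters $(\ell,\sigma)$.
\item \textup{(Translation length)} $\tau_X(g)$ satisfies the CLT with the same parameters.
\item \textup{(Zero variance)} $\sigma=0$ if and only if $d_X(o,go)-\ell\Vert g\Vert$ is bounded on $G$. In particular, $\sigma>0$ unless $G$ is word hyperbolic and the orbit map is a quasi-isometric embedding.
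\end{enumerate}
\end{theorem}

The action on $X$ need not be acylindrical or contain WPD elements. For thick combings the theorem adds the error term to \cite[Theorem 1.1]{GTT}. The main point is the acylindrically hyperbolic case.

Some hypothesis on $G$ is needed. If $F_2\times F_2$, with its standard generators, acts on the tree of the first factor, then $d_X(o,go)/n$ converges to the uniform law on $[0,1]$. For integer-valued functions the error cannot be smaller than a constant times $1/\sqrt n$. We do not know whether the logarithm can be removed.

Theorem \ref{T:main} rests on the following result, in which $\lambda=\lim(\#S_n)^{1/n}$. Thick renewal structures are defined in Section \ref{S:renewal}.

\begin{theorem}\label{T:structure}
Let $G$ be acylindrically hyperbolic, with any finite symmetric generating set $S$. Then $(G,S)$ has a thick renewal structure. In particular, there are $\lambda_1<\lambda$ and a periodic sequence $c_n\ge1$ such that
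\[
\#S_n=c_n\lambda^n+O(\lambda_1^n).
\]
\end{theorem}

This settles the question of purely exponential growth mentioned above. Ding--Yang \cite{DY2} show that purely exponential growth implies transcendence of the conjugacy growth series, so the conjecture of Antol\'in--Ciobanu \cite{AC} for acylindrically hyperbolic groups follows as well.

\subsection*{Applications}

In the following statements the finite symmetric generating set is arbitrary. The proofs are in Section \ref{S:apps}.

\subsubsection*{Hyperbolic manifolds}
In \cite{GTT} the next theorem is proved, without an error term, for geometrically finite manifolds and for $3$-manifolds. There the generating set must be enlarged when $\pi_1(M)$ is not word hyperbolic.

\begin{theorem}\label{T:manifold}
Let $M$ be a complete hyperbolic manifold of any dimension, with $\pi_1(M)$ finitely generated and not virtually abelian. Then the length of the closed geodesic freely homotopic to $g$ (zero if there is none) satisfies the CLT with $\ell,\sigma>0$.
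\end{theorem}

\subsubsection*{Mapping class groups and $\Out(F_N)$}
The method also reaches Teichm\"uller space, which is not hyperbolic.

\begin{theorem}\label{T:mcg}
Let $\Sigma$ be a closed orientable surface of genus at least $2$. Each of the following functions satisfies the CLT with some $\ell,\sigma>0$:
\begin{enumerate}
\item the translation length of $g\in\Mod(\Sigma)$ on the curve graph;
\item the logarithm of the stretch factor of $g\in\Mod(\Sigma)$ (zero if $g$ is not pseudo-Anosov);
\item the translation length of $g\in\Out(F_N)$, $N\ge3$, on the free factor graph.
\end{enumerate}
\end{theorem}

\subsubsection*{Word metrics and quasimorphisms}
For hyperbolic groups, CLTs for the following functions go back to \cite{CF, BH}.

\begin{theorem}\label{T:qm}
Let $G$ be acylindrically hyperbolic. The word length for any other finite generating set satisfies the CLT with $\ell>0$. Every unbounded quasimorphism satisfies the CLT with $\ell=0$ and $\sigma>0$.
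\end{theorem}

\subsection*{From automata to renewal theory}

The proof has five steps.

\begin{enumerate}
\item We fix an acylindrical action on a quasi-tree $Y$. If a path makes linear progress in $Y$ on both sides of a point, then every word geodesic with the same endpoints passes near that point. This is a form of the superlinear divergence in \cite{Sisto, MS}.

\item Elements with equal displacement in $Y$ generate free semigroups once a separator is inserted, as in \cite{Yang, FS}. Counting by displacement rather than by word length, we obtain purely exponential growth.

\item We cut normal forms at the break points of a height function, following Kesten's bridge decomposition \cite{Kesten} and Ornstein--Zernike theory \cite{CIV}. The pieces are exponentially rare, by a growth gap of the kind first proved in \cite{DY2}. At a cut, Cannon's argument leaves finitely many cone types. The result is a finite graph with countably many edges.

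\item As in \cite{GTT}, the loops at a vertex of a maximal component drive a random walk. A pigeonhole argument shows that these loops contain, up to bounded error, every element that makes linear progress. Hence all components have the same drift and variance.

\item We prove the CLT from a deviation inequality, in the spirit of \cite{MS}. For displacement, that inequality comes from a theorem of Boulanger--Mathieu--Sert--Sisto \cite{BMSS}.
\end{enumerate}

\section{Background}

Unnumbered constants $C,c>0$ may change from line to line.

\subsection{Hyperbolic spaces}

Let $X$ be a geodesic space with $(x,y)_o\ge\min\{(x,z)_o,(z,y)_o\}-\delta$ for all $o,x,y,z$. We set $\tau_X(g)=\lim d_X(o,g^ko)/k$. A semigroup of isometries is \emph{nonelementary} if it contains two independent loxodromic elements. The following is standard; see \cite[Section 3]{Gou}.

\begin{lemma}\label{L:chain}
Suppose that $(x_{i-1},x_{i+1})_{x_i}\le K$ and $d_X(x_{i-1},x_i)\ge 2K+4\delta+1$ for all $i$. Then $(x_i,x_k)_{x_j}\le K+2\delta$ for $i\le j\le k$, and $d_X(x_0,x_n)\ge\sum_i d_X(x_{i-1},x_i)-2n(K+\delta)$.
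\end{lemma}

Let $F$ be a set of three pairwise independent loxodromics. Their axes have bounded mutual Gromov products. So there is $K$ such that, for each $x\in X$, all but at most one $f\in F$ satisfy $(x,f^ko)_o\le K$ for every $k\in\Z$. We then say that $f$ \emph{avoids} $x$. Any two points are avoided by a common $f\in F$.

\begin{lemma}\label{L:nonel}
Let $\Gamma,\Gamma'$ be semigroups of isometries with $\Gamma'\subseteq B\Gamma B$ for a finite set $B$. If $\Gamma'$ is nonelementary, so is $\Gamma$.
\end{lemma}

\begin{proof}
Take a ping-pong pair in $\Gamma'$, and consider positive words in it with prescribed long prefixes and suffixes. This gives infinite sets $\Lambda^\pm\subseteq\partial X$ such that every $(\xi,\zeta)\in\Lambda^+\times\Lambda^-$ is the limit of $(g_no,g_n^{-1}o)$ for some $g_n\in\Gamma'$. Choose two such pairs with $B^{-1}\xi_1$, $B\zeta_1$, $B^{-1}\xi_2$, $B\zeta_2$ pairwise disjoint. Along subsequences, write $g_n=b\gamma_nb'$ with $b,b'\in B$ fixed and $\gamma_n\in\Gamma$. We get two sequences in $\Gamma$ whose forward and backward limits are four distinct points. By Lemma \ref{L:chain}, their late terms are independent loxodromics.
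\end{proof}

We use one result on random walks, the ``walking-away uniformly'' theorem of \cite[Section 2 and Appendix B]{BMSS}.

\begin{theorem}\label{T:BMSS}
Let $(W_k)$ be a random walk on a countable group of isometries of $X$. Suppose that $d_X(o,W_1o)$ has an exponential moment and that the support of $W_1$ generates a nonelementary semigroup. Then there are $C,c>0$ such that, for all $x\in X$ and all $k$,
\[
\Prob\big(d_X(x,W_ko)-d_X(x,o)\le ck\big)\le Ce^{-ck}.
\]
\end{theorem}

\subsection{Renewal structures}\label{S:renewal}

Assume $\lambda>1$. By submultiplicativity, $\#S_n\ge\lambda^n$. We write $|w|$ for the length of a word $w$ in $S$, and use the same letter for the element it represents. A set of words, or of elements, is \emph{thin} if it has $O(\lambda_1^n)$ members of length $n$ for some $\lambda_1<\lambda$.

\begin{definition}
A \emph{renewal structure} consists of a thin set of words $\mc E$ and nonempty thin sets of words $\mc P_i,\mc A_i,\mc Q_i$, $1\le i\le r$, with $\sum_{a\in\mc A_i}\lambda^{-|a|}=1$, such that the following holds. Every element of $G$ has exactly one expression of one of the forms
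\[
e\in\mc E\qquad\text{or}\qquad p\,a_1\cdots a_k\,q\quad(p\in\mc P_i,\ a_j\in\mc A_i,\ q\in\mc Q_i,\ k\ge0),
\]
and this expression is a geodesic word. The \emph{loop semigroup} $\Gamma_i$ is the set of products $a_1\cdots a_k$.

The structure is \emph{thick} if for each $i$ there are thin sets $E',P',Q'\subseteq G$ and a constant $C$ such that every $g\notin E'$ equals $p\gamma q$ with $p\in P'$, $\gamma\in\Gamma_i$, $q\in Q'$ and $\Vert p\Vert+\Vert\gamma\Vert+\Vert q\Vert\le\Vert g\Vert+C$.
\end{definition}

Fix $i$. Let $a_1,a_2,\dots$ be independent, with $\Prob(a_j=a)=\lambda^{-|a|}$ for $a\in\mc A_i$, and let $W_k=a_1\cdots a_k$. Then $u_n:=\lambda^{-n}\#(\Gamma_i\cap S_n)$ is the probability that $|W_k|=n$ for some $k$. Let $\theta$ be the greatest common divisor of the lengths in $\mc A_i$. Since $\mc A_i$ is thin, $\sum u_{\theta n}z^n=(1-\E z^{|a_1|/\theta})^{-1}$ is meromorphic near the closed unit disc. Its only pole there is a simple pole at $1$. Hence
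\begin{equation}\label{E:renewal}
u_n=u_\infty+O(e^{-cn})\quad\text{for } n\in\theta\Z,\qquad\text{with } u_\infty>0,
\end{equation}
and $u_n=0$ for other $n$. Summing over $i$, $p$ and $q$ gives
\begin{equation}\label{E:spheres}
\#S_n=c_n\lambda^n+O(\lambda_1^n)
\end{equation}
with $c_n\ge1$ periodic and $\lambda_1<\lambda$. We record two consequences.
\begin{itemize}
\item Outside $\nu_n$-measure $O(e^{-cR}+e^{-cn})$, we have $g=p\gamma q$ with $|p|+|q|\le R$. Given $(i,p,q)$, the element $\gamma$ is uniform in $\Gamma_i\cap S_{n-|p|-|q|}$.
\item If the word for $g\in S_n$ is split as $g_1g_2$ with $|g_1|=k$, then the law of $(g_1,g_2)$ is at most $C\,\nu_k\otimes\nu_{n-k}$.
\end{itemize}

\subsection{Graph structures}

Consider a directed graph with finitely many vertices and countably many edges, each labelled by a nonempty word. Each vertex carries a set of \emph{entry words} and a set of \emph{exit words}. An \emph{itinerary} consists of a finite path, an entry word at its first vertex and an exit word at its last vertex. It spells a word in the obvious way.

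\begin{lemma}\label{L:graph}
Suppose that $\#S_n=O(\lambda^n)$, that every vertex lies on an itinerary, and that the sets of labels, entry words and exit words are thin. Suppose that the itineraries, together with a thin set of words, give exactly one expression for each element of $G$, and that it is geodesic. Then there is a renewal structure in which each $\Gamma_i$ is the semigroup of loops at a vertex.
\end{lemma}

\begin{proof}
Let $M(z)$ be the matrix whose $(v,v')$ entry is $\sum z^{|b|}$, summed over the labels $b$ of edges from $v$ to $v'$. It converges for some $z>1/\lambda$. Paths between two given vertices inject into $G$ with a constant shift in length. So $\sum_kM(z)^k$ converges for $0<z<1/\lambda$, and $M(1/\lambda)$ has spectral radius at most $1$.

Call a strongly connected component \emph{maximal} if its block of $M(1/\lambda)$ has spectral radius $1$, and choose one vertex $v_i$ in each. By Perron--Frobenius, deleting the $v_i$ makes the spectral radius less than $1$ at $z=1/\lambda$, and so also slightly beyond. Thus the paths with no $v_i$ in their interior spell a thin set of words. Since $\#S_n\ge\lambda^n$, there is at least one $v_i$.

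Let $\mc A_i$ be the set of first return loops at $v_i$. The $(v_i,v_i)$ entry of $\sum_kM(z)^k$ is $(1-\sum_{a\in\mc A_i}z^{|a|})^{-1}$, and it blows up exactly at $z=1/\lambda$. Hence $\sum_{a\in \mc A_i}\lambda^{-|a|}=1$, and \eqref{E:renewal} holds.

Suppose there were a path from $v_i$ to $v_j$ with $i\ne j$. Adding loops at both ends of a shortest one would give $\sum_{k\le n}\lambda^{-k}\#S_k\ge cn^2$ for large $n$, a contradiction. So each itinerary visits at most one $v_i$. Cutting it at these visits gives the structure.
\end{proof}

A \emph{geodesic combing} is a finite directed graph with edges labelled by $S$ and an initial vertex from which every vertex can be reached. The paths from the initial vertex must spell geodesic words, one for each element of $G$. Following \cite{GTT}, the combing is \emph{thick} if, for each vertex $v$ of a component with growth rate $\lambda$, the loop semigroup $\Gamma_v$ satisfies $G=B\Gamma_vB$ for a finite set $B$. There are $O(\lambda^n)$ loops of length $n$ at $v$, so thickness gives $\#S_n=O(\lambda^n)$. Lemma \ref{L:graph} now yields the following.

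\begin{corollary}\label{C:combing}
A thick geodesic combing gives a thick renewal structure, with $G=B\Gamma_iB$ for all $i$ and some finite set $B$.
\end{corollary}

\subsection{Acylindrical actions}

An action is \emph{acylindrical} if for each $r$ there are $D,N$ such that at most $N$ elements move two given points at distance at least $D$ by at most $r$ each. A group is \emph{acylindrically hyperbolic} if it has a nonelementary acylindrical action on a hyperbolic space. In such an action, a subgroup without loxodromics has bounded orbits, the centralizer of a loxodromic is virtually cyclic, and two loxodromics that are not independent have common nonzero powers \cite{Osin, DGO}.

By Balasubramanya \cite{Bal}, an acylindrically hyperbolic group $G$ has a possibly infinite generating set whose Cayley graph $Y$ is a quasi-tree on which $G$ acts acylindrically and nonelementarily. Adding $S$ to this set, we may assume that $Y$ contains the Cayley graph of $(G,S)$. Write $|g|_Y=d_Y(1,g)$, so that $|g|_Y\le\Vert g\Vert$. Gromov products $(\cdot,\cdot)_1$ are taken in $Y$, and $d_S$ is the word metric.

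By Kerr \cite{Kerr}, every quasi-tree is $(1,C)$-quasi-isometric to a tree. So there are a tree $T$, a constant $L\ge1$ and an $L$-Lipschitz map $\pi\colon Y\to T$ with
\[
|d_T(\pi x,\pi x')-d_Y(x,x')|\le L\qquad\text{for all }x,x'\in Y.
\]
The map $\pi$ is not equivariant.

\section{Word geodesics and the quasi-tree}\label{S:geometry}

In Sections \ref{S:geometry}--\ref{S:structure} the group $G$ is acylindrically hyperbolic. We view a word $w$ as a path $w(t)$, $0\le t\le|w|$, starting at $1$.

\subsection{Quick crossings}

\begin{lemma}\label{L:meet}
Fix $r$, and let $D$ be large enough. For every $\rho$ there is $R_0$ with the following property. Suppose that $d_T(y,y')=D$, that $\pi g,\pi h$ are within $r$ of $y$, and that $\pi g',\pi h'$ are within $r$ of $y'$. If $d_S(g,g')\le\rho$ and $d_S(h,h')\le\rho$, then $d_S(g,h)\le R_0$.
\end{lemma}

\begin{proof}
Put $k=g^{-1}h$, $a=g^{-1}g'$, $b=h^{-1}h'$ and $r_1=2r+L$. Then $d_Y(1,k)\le r_1$, $d_Y(a,kb)\le r_1$ and $|b|_Y\ge D-r_1$. If $k'$ also satisfies the first two inequalities, then $k^{-1}k'$ moves both $1$ and $b$ by at most $2r_1$. By acylindricity, there are finitely many $k$ for each pair $(a,b)$. There are also finitely many pairs.
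\end{proof}

Fix $D\ge L$ as in the lemma for $r=L$. Thus, if two paths of length at most $\rho$ in the Cayley graph have images in $T$ that both run from $y$ to $y'$, with $d_T(y,y')=D$, then they start within some word distance $R_0(\rho)$ of each other.

The next lemma is a version of the anchored length estimate of Ding--Yang \cite{DY2}. We give a short proof.

\begin{lemma}\label{L:backtrack}
Let $\eta>0$, and let $m$ be large enough. If $w=w_1\cdots w_k$ is a geodesic word with $|w_j|=m$ for all $j$, then $|w|_Y\ge\sum_j|w_j|_Y-\eta mk$.
\end{lemma}

\begin{proof}
Let $x_j=\pi w(jm)$ and $I_j=[x_{j-1},x_j]$. We first show that, for large $m$, two segments $I_i,I_j$ with $i\ne j$ overlap in length less than $\eta m$. Otherwise, mark $\lfloor\eta m/D\rfloor$ consecutive subsegments of length $D$ in the overlap. Orient the two subpaths $w_i,w_j$ so that they traverse the overlap in the same direction. Each of them crosses the subsegments in disjoint time intervals, delimited by its last visits to the marks. With $\rho=4D/\eta$, at least $\eta m/2D-1$ subsegments are crossed in time at most $\rho$ by both. So $w_i$ has that many points within $R_0(\rho)$ of $w_j$, at times at least $1$ apart. Since $w$ is geodesic, there are at most $R_0(\rho)+1$ such points. This is a contradiction for large $m$.

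Inductively, $[x_0,x_j]$ is a concatenation of pieces contained in distinct segments $I_i$, $i\le j$. Passing to $[x_0,x_{j+1}]$ erases a terminal segment contained in $I_{j+1}$, and appends one new piece. The erased segment consists of $n_j$ whole pieces and part of at most one more, each of length less than $\eta m$. Only $k$ pieces are ever created, so $\sum n_j\le k$. The total erased length is therefore at most $2\eta mk$, and $d_T(x_0,x_k)\ge\sum_j d_T(x_{j-1},x_j)-4\eta mk$. Replacing $\eta$ with $\eta/5$ and increasing $m$ proves the lemma.
\end{proof}

\subsection{Taut paths}

\begin{definition}
Let $0<\kappa\le1$. A word $w$ is \emph{$(\kappa,C)$-taut at time $t$} if
\[
d_Y(w(s),w(s'))\ge\kappa(s'-s)-C\qquad\text{whenever } s\le t\le s'.
\]
It is \emph{$(\kappa,C)$-progressive} if it is $(\kappa,C)$-taut at the times $0$ and $|w|$. A group element is $(\kappa,C)$-progressive if some word representing it is.
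\end{definition}

Moving $t$ by $R$ increases $C$ by at most $R$. Multiplying a progressive word on both sides by words of length at most $R$ increases $C$ by at most $4R$.

\begin{lemma}[Gluing]\label{L:glue}
For each $\kappa$ there is $A$ with the following property. If $w_1,w_2$ are $(\kappa,C)$-progressive and $(w_1^{-1},w_2)_1\le K$, then $w=w_1w_2$ is $(\kappa,A(C+K+1))$-taut at $t=|w_1|$, and progressive with the same constants.
\end{lemma}

\begin{proof}
Here $O(1)$ means $O_\kappa(C+K+1)$. Let $x_-,x,x_+$ be the images in $T$ of $w(0)$, $w(t)$, $w(|w|)$. The segments $[x,x_-]$ and $[x,x_+]$ share a length $k=O(1)$. Let $s\le t\le s'$. Let $y$ be the projection of $\pi w(s)$ to $[x,x_-]$, and $y'$ that of $\pi w(s')$ to $[x,x_+]$.

The path $\pi w$ visits $y$ at a time at most $s$, so $d_T(x,y)\ge\kappa(t-s)-O(1)$. Likewise $d_T(x,y')\ge\kappa(s'-t)-O(1)$. If both distances exceed $k$, then
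\[
d_T(\pi w(s),\pi w(s'))\ge d_T(x,y)+d_T(x,y')-2k\ge\kappa(s'-s)-O(1).
\]
If $d_T(x,y)\le k$, then $t-s=O(1)$, and the same bound holds because $w_2$ is progressive. The remaining case is symmetric. Finally, tautness at $t$ and progressivity of $w_1,w_2$ imply that $w$ is progressive.
\end{proof}

\begin{lemma}[Passing]\label{L:pass}
For each $\kappa$ there is $A$ with the following property. Let $w$ be $(\kappa,C)$-taut at $t$, and let $q$ be a geodesic word for the same element. Then there is a time $t^*$ such that $d_S(w(t),q(t^*))\le A(C+1)$ and $q$ is $(\kappa/2,A(C+1))$-taut at $t^*$.
\end{lemma}

\begin{proof}
Here $O(1)$ means $O_\kappa(C+1)$. Let $J\subseteq T$ be the segment joining the endpoints of $\pi w$. Let $x_w(s)$ and $x_q(s)$ be the projections of $\pi w(s)$ and $\pi q(s)$ to $J$. Identify $J$ with an interval $[\alpha,\beta]$, oriented like $w$, so that $x_w(t)=0$.

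We claim that
\begin{equation}\label{E:speed}
|s-t|\le|x_w(s)|/\kappa+O(1)\qquad\text{for all } s.
\end{equation}
Say $s\ge t$. The path $\pi w$ visits the point $0\in J$ at a time at most $t$, and it visits $x_w(s)$ at a time at least $s$. Tautness gives \eqref{E:speed}. The case $s\le t$ is symmetric.

Put $\rho=6D/\kappa$ and $R_0=R_0(\rho)$. For $jD\in J$, let $e_w(j)$ and $e_q(j)$ be the last times at which $\pi w$ and $\pi q$ visit $jD$. They increase with $j$. Call $j$ \emph{quick} if $e_w(j+1)-e_w(j)$ and $e_q(j+1)-e_q(j)$ are defined and at most $\rho$. The \emph{meetings} are, in order, the triples
\[
(\alpha,0,0),\qquad (jD,e_w(j),e_q(j))\ \text{ for quick } j,\qquad(\beta,|w|,|q|).
\]
By Lemma \ref{L:meet}, each meeting $(y,s,u)$ has $d_S(w(s),q(u))\le R_0$.

Let $(y,s,u)$ and $(y',s',u')$ be consecutive meetings. Since $q$ is geodesic, $u'-u\le s'-s+2R_0$. Between the two meetings there are at least $(y'-y)/D-2$ indices that are not quick, and each costs $w$ or $q$ a time greater than $\rho$. With \eqref{E:speed}, this gives
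\[
\rho\big((y'-y)/D-2\big)\le 2(s'-s)+2R_0\le 2(|y|+|y'|)/\kappa+O(1).
\]
That is,
\begin{equation}\label{E:gaps}
y'-y\le(|y|+|y'|)/3+O(1).
\end{equation}
Apply this to consecutive meetings with $y\le0\le y'$. We find a meeting $(y_0,s_0,t^*)$ with $y_0=O(1)$. Then $s_0=t+O(1)$ by \eqref{E:speed}, so $q(t^*)$ is within $O(1)$ of $w(t)$.

It remains to prove tautness. Let $v>t^*$, and take consecutive meetings with $u<v\le u'$. Then $y\ge y_0$, so \eqref{E:gaps} gives $y'\le2y+O(1)$. Also $x_q(v)\ge y$, because $u$ is a last visit or $y=\alpha$. Hence
\[
v-t^*\le u'-t^*\le s'-s_0+2R_0\le y'/\kappa+O(1)\le 2x_q(v)/\kappa+O(1).
\]
The same argument for the reversed paths produces a time within $O(1)$ of $t^*$, since $q$ is geodesic. It gives $t^*-v\le-2x_q(v)/\kappa+O(1)$ for $v\le t^*$. Projection to $J$ is $1$-Lipschitz, so these two inequalities prove tautness.
\end{proof}

\section{Purely exponential growth}

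Fix a set $F$ of three pairwise independent loxodromics of $Y$, and a word for each of them. There are $\kappa_F,C_F$ such that the words $f^N$, for $f\in F$ and $N\ge1$, are $(\kappa_F,C_F)$-taut at every time.

\begin{lemma}\label{L:free}
There are $D_0\ge1$, $M$ and a finite set $F_0\subseteq G$ with the following property. For each integer $j\ge D_0$, the shell $\{g:|g|_Y=j\}$ is a union of $M$ sets $\Omega$. For each $\Omega$ there is $z\in F_0$ such that the elements $gz$, $g\in\Omega$, freely generate a free semigroup, and
\[
|g_1z\cdots g_kz|_Y\ge kj\qquad\text{for all } g_1,\dots,g_k\in\Omega.
\]
\end{lemma}

\begin{proof}
Split the shell into three sets according to an $f\in F$ that avoids both $g$ and $g^{-1}$. Put $z=f^N$. If $N$ and $D_0$ are large, Lemma \ref{L:chain} applies to $1,g_1,g_1z,g_1zg_2,\dots$ and gives the inequality.

Suppose that $g_1z\cdots g_kz=h_1z\cdots h_lz$. By Lemma \ref{L:chain}, the points $g_1,h_1,g_1z,h_1z$ lie near a geodesic from $1$ to this element. Moreover $|g_1|_Y=|h_1|_Y$, and $|g_1z|_Y$ and $|h_1z|_Y$ differ by at most $2K$. So $h_1^{-1}g_1$ moves $1$ and $z$ by at most a constant that does not depend on $N$ or $j$. For a fixed large $N$, acylindricity confines $h_1^{-1}g_1$ to a finite symmetric set $\Phi$.

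Colour $G$ with $\#\Phi$ colours so that distinct elements $g,h$ with $h^{-1}g\in\Phi$ have different colours. Within a colour class we get $g_1=h_1$, and freeness follows by induction.
\end{proof}

Fix $z_0$ with $|z_0|_Y\ge2D_0$. If $|g|_Y<D_0$, then $|gz_0|_Y\ge D_0$. So the finite set $F_1=F_0\cup z_0F_0$ has the following property:
\begin{equation}\label{E:lox}
\text{for every $g\in G$ there is $z\in F_1$ such that $gz$ is loxodromic on $Y$.}
\end{equation}

\begin{proposition}\label{P:growth}
There is $C_1\ge1$ such that, for all $R\ge0$ and all $n$,
\[
\sum_{|g|_Y\le R}\lambda^{-\Vert g\Vert}\le C_1(R+1)\qquad\text{and}\qquad\#S_n\le C_1^2\lambda^n.
\]
\end{proposition}

\begin{proof}
Suppose that a finite set $\Omega'$ freely generates a free semigroup, and let $b=\max_{\Omega'}\Vert g\Vert$. Then $(\sum_{\Omega'}\lambda^{-\Vert g\Vert})^k\le\sum_{\Vert g\Vert\le kb}\lambda^{-\Vert g\Vert}$, which grows subexponentially in $k$. So $\sum_{\Omega'}\lambda^{-\Vert g\Vert}\le1$. By Lemma \ref{L:free}, the sum of $\lambda^{-\Vert g\Vert}$ over a shell of radius at least $D_0$ is uniformly bounded. Multiplying by $z_0$ handles the smaller shells. This proves the first inequality.

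Put $b_n=\lambda^{-n}\#S_n$. Since $|g|_Y\le\Vert g\Vert$, we have $\sum_{j\le n}b_j\le C_1(n+1)$. Also $b_n\le b_jb_{n-j}$, so
\[
(n+1)\sqrt{b_n}\le\sum_{j=0}^n\sqrt{b_jb_{n-j}}\le\sum_{j=0}^nb_j\le C_1(n+1).\qedhere
\]
\end{proof}

\section{Construction of the renewal structure}\label{S:structure}

\subsection{Cuts}

Order $S$. Let $\nf(g)$ be the lexicographically first geodesic word for $g$, and let $\mc L$ be the set of these normal forms. It is closed under taking subwords.

Given $\epsilon>0$ and $m\ge1$, call $g\in S_m$ \emph{slow} if $|g|_Y<2\epsilon m$. Call $(\epsilon,m)$ \emph{admissible} if
\begin{itemize}
\item $4C_1^2(5C_1\epsilon)^{1/4}\le1$;
\item Lemma \ref{L:backtrack} holds for $m$ with $\eta=\epsilon/2$;
\item at most $5C_1\epsilon\lambda^m$ elements of $S_m$ are slow.
\end{itemize}
For every small $\epsilon$ there are arbitrarily large admissible $m$. Indeed, for $M\ge1/\epsilon$, Proposition \ref{P:growth} gives
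\[
\sum_{M\le m<2M}\lambda^{-m}\#\{g\in S_m \text{ slow}\}\le C_1(4\epsilon M+1)\le5C_1\epsilon M.
\]

Fix an admissible pair. Split $w\in\mc L$, from the left, into \emph{blocks} $w_1,\dots,w_k$ of length $m$ and a shorter remainder. Define the height
\[
H(j)=\sum_{i\le j}\big(|w_i|_Y-\epsilon m\big),\qquad 0\le j\le k.
\]
The time $jm$ is a \emph{cut} of $w$ if $H(i)\le H(j)\le H(i')$ whenever $i\le j\le i'$.

\begin{lemma}\label{L:cuts}
\begin{enumerate}
\item The words in $\mc L$ with at most two cuts form a thin set.
\item A word in $\mc L$ is $(\epsilon/2,4m)$-taut at each of its cuts.
\item If $w\in\mc L$ is $(2\epsilon,\epsilon m)$-taut at $jm$, then $jm$ is a cut.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $b$ of the $k$ blocks are slow. Let $H'$ be the walk with step $-1$ at slow blocks and $+1$ at the others. Each increment of $H$ is at least $\epsilon m$ times that of $H'$. The walk $H'$ reaches a new maximum at least $k-2b$ times, so at most $2b$ times fail to be maxima of the past. Likewise, at most $2b$ times fail to be minima of the future. So there are at least $k+1-4b$ cuts. If there are at most two, then $b\ge(k-1)/4$. The number of such words with $k$ blocks is at most
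\[
C\,2^k(C_1^2\lambda^m)^k(5C_1\epsilon)^{(k-1)/4}=O(2^{-k}\lambda^{mk}).
\]

(2) If $jm$ is a cut and $i\le j\le i'$, then $H(i')\ge H(i)$. Lemma \ref{L:backtrack} gives $d_Y(w(im),w(i'm))\ge\epsilon m(i'-i)/2$. Now round arbitrary times towards $jm$.

(3) Consider the $l\ge1$ blocks just before, or just after, the time $jm$. By the triangle inequality, the sum of their $Y$-lengths is at least $2\epsilon ml-\epsilon m\ge\epsilon ml$.
\end{proof}

Let $\mc U$ be the set of words in $\mc L$ that end at a cut; their lengths are multiples of $m$. Let $\mc V$ be the set of words in $\mc L$ that begin at a cut. A \emph{bridge} is a word in $\mc U\cap\mc V$. It is \emph{irreducible} if it has exactly two cuts. Bridges are $(\epsilon/2,4m)$-progressive.

If $u\in\mc U$, $v\in\mc V$ and $uv\in\mc L$, then the cuts of $uv$ are exactly those of $u$ and those of $v$. Hence a word of $\mc L$ with at least one cut factors uniquely as
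\begin{equation}\label{E:factor}
p\,b_1\cdots b_k\,q,
\end{equation}
where the $b_j$ are irreducible bridges, and $p\in\mc U$ and $q\in\mc V$ have one cut each.

\begin{corollary}\label{C:generic}
There are $\kappa_0,C_0$ such that every word of $\mc L$ outside a thin set equals $p\beta q$, where $\beta$ is $(\kappa_0,C_0)$-progressive and $p,q$ belong to thin sets. Moreover,
\[
\nu_n\{g:\nf(g)\text{ is not $(\kappa_0,R)$-progressive}\}\le Ce^{-cR}\qquad\text{for all } n,R.
\]
\end{corollary}

\begin{proof}
Fix one admissible pair, and use \eqref{E:factor} and Lemma \ref{L:cuts}. For the second claim we may assume $n>R$. By Proposition \ref{P:growth}, outside measure $Ce^{-cR}$ the factorization exists and has $|p|,|q|\le(R-C_0)/4$.
\end{proof}

The constants $\kappa_0,C_0$ are now fixed. The pair $(\epsilon,m)$ will still vary.

\subsection{Finitely many cone types}

For $u\in\mc U$, let $\Fol(u)=\{v\in\mc V:uv\in\mc L\}$.

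\begin{lemma}\label{L:types}
There are only finitely many sets $\Fol(u)$.
\end{lemma}

\begin{proof}
Let $R$ be the bound in Lemma \ref{L:pass} for $(\epsilon/2,4m+2)$-taut words. The \emph{type} of $u$ records, for each $x$ with $\Vert x\Vert\le2R$, the number $\Vert ux\Vert-\Vert u\Vert$ and whether $\nf(ux)$ precedes $u$ lexicographically. There are finitely many types. We show that the type determines $\Fol(u)$.

Suppose that $u,u'$ have the same type and that $v\in\Fol(u)\setminus\Fol(u')$. Replacing $v$ with a prefix, we may assume that $u'v\notin\mc L$ but that deleting its last letter gives a word of $\mc L$. That word has a cut at $|u'|$, so $u'v$ is $(\epsilon/2,4m+2)$-taut there. Therefore $\nf(u'v)$ passes within $R$ of $u'$. Write $\nf(u'v)=\nf(u'x)\,y$ with $\Vert x\Vert\le R$. Then $\nf(ux)\,y$ represents $uv$.

If $u'v$ is not geodesic, equality of types shows that $\nf(ux)\,y$ is shorter than $uv$. This is impossible. If $u'v$ is geodesic, we can instead choose the splitting with $\Vert u'x\Vert=|u'|$ and $\Vert x\Vert\le2R$. We cannot have $x=1$, since then $y=v$, both being normal forms. So $\nf(u'x)$ precedes $u'$. Then $\nf(ux)$ precedes $u$ and has the same length, which contradicts $uv\in\mc L$.
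\end{proof}

Define a graph whose vertices are the sets $\Fol(u)$. For each irreducible bridge $b\in\Fol(u)$, draw an edge labelled $b$ from $\Fol(u)$ to
\[
\Fol(ub)=\{v\in\mc V:bv\in\Fol(u)\}.
\]
The right side depends only on $\Fol(u)$ and $b$. A word $p\in\mc U$ with one cut is an entry word at $\Fol(p)$. The exit words at a vertex are its members with one cut. By \eqref{E:factor}, the itineraries correspond bijectively to the words of $\mc L$ with at least one cut. By Lemma \ref{L:cuts}(1) and Proposition \ref{P:growth}, Lemma \ref{L:graph} applies.

Thus \emph{each admissible pair gives a renewal structure}. Its loops are bridges. The cuts of a loop are the times at which it visits vertices of the graph.

\subsection{Thickness}

\begin{proposition}\label{P:thick}
For every $\kappa>0$ there is an admissible pair whose renewal structure has the following property. For every $C$ there is a finite set $B\subseteq G$ such that all $(\kappa,C)$-progressive elements lie in $B\Gamma_iB$, for every $i$.
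\end{proposition}

\begin{proof}
We may assume $\kappa\le\min\{\kappa_0,\kappa_F\}$. Let $R_1$ be the bound in Lemma \ref{L:pass} for $(\kappa/2,C_F)$-taut words, and $R_2$ the bound for $(\kappa/8,R_1)$-taut words. Put $R_3=2(R_1+R_2)+1$. Choose an admissible pair with $\epsilon\le\kappa/32$ and $\epsilon m\ge R_2+R_3$.

Fix $i$ and $C$, and write $\Gamma=\Gamma_i$. By \eqref{E:renewal} and Corollary \ref{C:generic}, after increasing $C\ge C_F$ we may assume the following. For all large $s\in\theta\Z$, at least $c\lambda^s$ of the normal forms in $\Gamma\cap S_s$ are $(\kappa,C)$-progressive. Let $h$ be a $(\kappa,C)$-progressive word.

\smallskip
\emph{Step 1: inserting $h$.} Let $u,v\in\Gamma$ be $(\kappa,C)$-progressive normal forms, and let $N$ be large. Choose $f'\in F$ avoiding $h^{-1}$ and $v$. Then choose $f\in F$ avoiding $u^{-1}$ and $hf'^Nv$. Put
\[
w=w(u,v)=u\,f^N\,h\,f'^N\,v.
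\]
By hyperbolicity, $|w|_Y$ is at least the sum of the $Y$-lengths of the five factors minus $8K+4\delta$. So the Gromov products between adjacent subproducts are bounded. By Lemma \ref{L:glue}, $w$ is $(\kappa,C')$-taut at its four junctions, with $C'$ independent of $N,h,u,v$. Let $R'$ be the corresponding bound in Lemma \ref{L:pass}.

Call a time \emph{central} if it lies in the middle third of $f^N$ or of $f'^N$. An interval containing a central time either stays within that factor, or contains a junction and has length at least $N/3$. So if $N\ge6C'/\kappa$, then $w$ is $(\kappa/2,C_F)$-taut at every central time. We fix $N$ large in terms of $\kappa,C',m$ and $R_3$, independently of $h$.

\smallskip
\emph{Step 2: a coincidence.} Let $\Delta\in\theta\Z$ be large, and let $n=(l+1)\Delta$. For $s\in\{\Delta,2\Delta,\dots,l\Delta\}$, consider the pairs $(u,v)$ as above with $|u|=s$ and $|v|=n-s$. There are at least $c^2\lambda^n$ of them. The normal form of the element $w(u,v)$ passes within $R'$ of $u$, at a time within $R'$ of $s$. So, for fixed $s$, this element determines $(u,v)$ up to boundedly many choices.

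We obtain $l$ sets, each of size at least $c'\lambda^n$, in the ball of radius $n+|h|+2N\max_F|f|$. By Proposition \ref{P:growth}, two of them meet if $l$ is large in terms of $h$ and $N$. So there are words $w_1=w(u_1,v_1)$ and $w_2=w(u_2,v_2)$ representing the same element, with $|u_2|\ge|u_1|+\Delta$.

\smallskip
\emph{Step 3: finding $h$ in $u_2$.} Let $q$ be a geodesic word for this element. Lemma \ref{L:pass}, applied to $w_2$, gives a time $t_2\ge|u_2|-R'$ with $q(t_2)$ within $R'$ of $u_2$. Let $q'$ be the prefix of $q$ of length $t_2$, followed by a word of length at most $R'$ leading to $u_2$.

Let $t$ be a central time of $w_1$. By Lemma \ref{L:pass}, $q$ is $(\kappa/4,R_1)$-taut at a time $t^*$ with $d_S(q(t^*),w_1(t))\le R_1$. If $\Delta$ is large in terms of $h$, $N$ and $R'$, then $t_2-t^*\ge16R'/\kappa$. It follows that $q'$ is $(\kappa/8,R_1)$-taut at $t^*$. Now apply Lemma \ref{L:pass} to $q'$ and the geodesic $u_2$. We find that $u_2$ is $(\kappa/16,R_2)$-taut at a time $\hat t$ with
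\[
d_S(u_2(\hat t),w_1(t))\le R_1+R_2.
\]

When $t$ increases by $1$, the time $\hat t$ changes by at most $R_3$. Since $N$ is large, $\hat t$ varies by more than $m$ as $t$ runs through either middle third. So, for each middle third, some multiple of $m$ is within $R_3$ of some $\hat t$. By Lemma \ref{L:cuts}(3), this multiple is a cut of $u_2$. We obtain cuts $t_a,t_b$ such that $u_2(t_a)$ and $u_2(t_b)$ are within $2R_3$ of points $x_a$ and $x_b$ in the first and second middle thirds of $w_1$.

Lemma \ref{L:pass}, applied to the prefix of $w_1$ ending at $x_b$, gives
\[
\Vert x_b\Vert\ge\Vert x_a\Vert+d_S(x_a,x_b)-2R_1\ge\Vert x_a\Vert+\kappa N/3-C_F-2R_1.
\]
Hence $t_a<t_b$, as $N$ is large. The subword $y$ of $u_2$ between $t_a$ and $t_b$ labels a path in the component of the graph containing $\Gamma$. So $y$ becomes an element of $\Gamma$ after attaching, at each end, one of finitely many fixed paths. Finally, $h$ differs from $y$ by multiplication on both sides by elements of length at most $2R_3+N\max_F|f|$. None of these bounds depends on $h$.
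\end{proof}

\begin{proof}[Proof of Theorem \ref{T:structure}]
Take the structure of Proposition \ref{P:thick} for any $\kappa\le\kappa_0$. In the factorization $p\beta q$ of Corollary \ref{C:generic}, write $\beta=b\gamma b'$ with $\gamma\in\Gamma_i$ and $b,b'\in B$. The factorization $(pb)\gamma(b'q)$ shows that the structure is thick. The asymptotic formula is \eqref{E:spheres}.
\end{proof}

\section{CLT for renewal structures}

In this section $(G,S)$ is any pair with a thick renewal structure. For $\varphi\colon G\to\R$, put $\partial\varphi(g,h)=\varphi(gh)-\varphi(g)-\varphi(h)$.

\begin{definition}
The function $\varphi$ is \emph{almost additive} if $|\varphi(agb)-\varphi(g)|\le C(\Vert a\Vert+\Vert b\Vert)$ for all $a,b,g\in G$, and
\begin{equation}\label{E:dev}
\nu_n\{g:|\partial\varphi(h,g)|+|\partial\varphi(g,h)|\ge R\}\le Ce^{-cR}
\end{equation}
for all $h\in\Gamma_1\cup\dots\cup\Gamma_r$ and all $n,R$.
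\end{definition}

\begin{theorem}\label{T:abstract}
An almost additive function $\varphi$ satisfies the CLT with some parameters $(\ell,\sigma)$. Moreover, $\sigma=0$ if and only if $\varphi-\ell\Vert\cdot\Vert$ is bounded on $\Gamma_1$.
\end{theorem}

We use the phrase ``satisfies the CLT'' in the same sense for any sequence of random variables. The property is unaffected by shifting $n$ by $O(\log n)$, or by changing the variables by $O(\log n)$ outside an event of probability $O(1/n)$.

\subsection{The stopped random walk}

Fix $i$, and let $(W_k)$ be the walk on $\Gamma=\Gamma_i$ from Section \ref{S:renewal}. Let $Z_n$ be the first $W_k$, $k\ge0$, with $|W_k|\ge n$, and put $\Phi_n=\varphi(Z_n)$. The overshoot $O_n=|Z_n|-n$ satisfies $\Prob(O_n=j)\le\Prob(|a_1|>j)\le Ce^{-cj}$ for $n\ge1$.

\begin{lemma}\label{L:split}
Let $n=n_1+\dots+n_K$. Then $\Phi_n$ can be coupled with independent variables $\Phi^{(l)}$, distributed as $\Phi_{n_l}$, so that $\Delta=\Phi_n-\sum_l\Phi^{(l)}$ satisfies $\E e^{c|\Delta|}\le C^K$.
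\end{lemma}

\begin{proof}
For $\Omega\subseteq G$ we have $\Prob(Z_n\in\Omega,\ O_n=j)\le C\min\{e^{-cj},\nu_{n+j}(\Omega)\}$. Summing over $j$ shows that $\partial\varphi(h,Z_n)$ has an exponential tail, uniformly in $n$ and $h\in\Gamma$.

Restarting the walk after each stopping time gives independent copies $Z^{(l)}$ of $Z_{n_l}$, with overshoots $O^{(l)}$. The word $Z_n$ is a prefix of $Z^{(1)}\cdots Z^{(K)}$, and the lengths differ by at most $\sum O^{(l)}$. Hence
\[
|\Delta|\le\sum_l\Big(CO^{(l)}+\big|\partial\varphi(Z^{(1)}\cdots Z^{(l-1)},Z^{(l)})\big|\Big).
\]
Given the past, each summand has a uniformly bounded exponential moment.
\end{proof}

Write $\bar\Phi_n=\Phi_n-\E\Phi_n$ and $s_n^2=\Var\Phi_n$.

\begin{lemma}\label{L:moments}
There are $\ell_i\in\R$ and $\sigma_i\ge0$ with $\E\Phi_n=\ell_in+O(1)$ and $s_n=\sigma_i\sqrt n+O(1)$. Moreover, $\Vert\bar\Phi_n\Vert_{L^4}=O(\sqrt n)$.
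\end{lemma}

\begin{proof}
By Lemma \ref{L:split}, $\E\Phi_n$ is additive up to a bounded error. This gives $\ell_i$. The same lemma gives $|s_{Kn}-\sqrt Ks_n|\le C_K$. With $K=2$, we see that $\sigma(n)=\lim_js_{2^jn}/\sqrt{2^jn}$ exists and that $s_n=\sigma(n)\sqrt n+O(1)$. With general $K$, we get $\sigma(K)=\sigma(1)$.

Let $M_j=\max_{n\le2^j}\Vert\bar\Phi_n\Vert_{L^4}$. Splitting in half and expanding the fourth power of a sum of two independent centered variables gives $M_{j+1}\le2^{1/4}M_j+C2^{j/2}$. So $M_j=O(2^{j/2})$.
\end{proof}

\begin{proposition}\label{P:BE}
The sequence $\Phi_n$ satisfies the CLT with parameters $(\ell_i,\sigma_i)$.
\end{proposition}

\begin{proof}
If $\sigma_i=0$, this follows from Lemma \ref{L:moments}. Assume $\sigma_i>0$. Put $\chi_n(t)=\E e^{\mathrm it\bar\Phi_n}$ and $\gamma_n(t)=e^{-s_n^2t^2/2}$. We first show that
\begin{equation}\label{E:char}
|\chi_n(t)-\gamma_n(t)|\le C|t|^3n\log(2n).
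\end{equation}
Let $a=\lfloor n/2\rfloor$ and $b=n-a$. Write $\bar\Phi_n=U+\bar\Delta$, where $U$ is a sum of independent copies of $\bar\Phi_a$ and $\bar\Phi_b$, and $\bar\Delta$ is centered with bounded moments. Put $V=s_n^2-s_a^2-s_b^2=O(\sqrt n)$. The function $e^{\mathrm ix}-1-\mathrm ix+x^2/2$ has derivative at most $x^2/2$ in modulus. Hence
\[
\chi_n-\chi_a\chi_b=-Vt^2/2+O\big(|t|^3\,\E[\,|\bar\Delta|(|U|+|\bar\Delta|)^2]\big)=-Vt^2/2+O(|t|^3n).
\]
By the mean value theorem and the bound $1-e^{-x}\le\sqrt x$, we also have $\gamma_n-\gamma_a\gamma_b=-Vt^2/2+O(|t|^3n)$. Therefore
\[
|\chi_n-\gamma_n|\le|\chi_a-\gamma_a|+|\chi_b-\gamma_b|+C|t|^3n,
\]
and \eqref{E:char} follows by induction.

Let $A=8/\sigma_i^2$ and $n_t=\lceil A/t^2\rceil$. By \eqref{E:char}, $|\chi_{n_t}(t)|\le1/4$ for small $t\ne0$. Lemma \ref{L:split} gives $|\chi_n(t)|\le|\chi_{n_t}(t)|+C|t|$ for $n\ge n_t$. So there is $t_0>0$ such that
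\[
|\chi_n(t)|\le1/2\qquad\text{if } |t|\le t_0 \text{ and } nt^2\ge A.
\]
If $nt^2\le A$ and $n$ is large, then \eqref{E:char} gives $|\chi_n(t)|\le e^{-cnt^2}$. Both bounds also hold for $\gamma_n$.

Given a large $N$, put $K=\lceil\log_2N\rceil$ and $n=\lfloor N/K\rfloor$. The preceding estimates give
\[
\int_{-t_0}^{t_0}\frac{|\chi_n^K-\gamma_n^K|}{|t|}\,dt\le CKn\log N\int_\R t^2e^{-c(K-1)nt^2}\,dt+C2^{-K}\log N=O\left(\frac{\log N}{\sqrt N}\right).
\]
By Esseen's smoothing inequality \cite[XVI.3]{Feller}, the distribution function of a sum of $K$ independent copies of $\bar\Phi_n$ is uniformly within $O(\log N/\sqrt N)$ of that of a centered Gaussian of variance $Ks_n^2$.

Apply Lemma \ref{L:split} with $K$ parts equal to $n$ and one part smaller than $K$. Outside probability $O(1/N)$, the variable $\Phi_N-\ell_iN$ differs from this sum by $O(\log N)$. Finally, $\sqrt Ks_n=\sigma_i\sqrt N+O(\sqrt K)$.
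\end{proof}

\subsection{From the walk to the counting measure}

\begin{proof}[Proof of Theorem \ref{T:abstract}]
\emph{Loops.} Let $n\in\theta\Z$ be large. Conditioned on the event that some $W_k$ has length $n$, that $W_k$ is uniform in $\Gamma_i\cap S_n$. Let $b=\lceil C\log n\rceil$ with $C$ large. The conditioning multiplies $\Prob(Z_{n-2b}=g)$ by $u_{n-\Vert g\Vert}/u_n$. By \eqref{E:renewal}, this factor is bounded, and it is $1+O(1/n)$ when $\Vert g\Vert\le n-b$. Since $\Prob(O_{n-2b}>b)=O(1/n)$, the law of $Z_{n-2b}$ changes by $O(1/n)$ in total variation. Also $\varphi(W_k)-\Phi_{n-2b}=O(\log n)$. So $\varphi$ satisfies the CLT on the sets $\Gamma_i\cap S_n$, with parameters $(\ell_i,\sigma_i)$.

\smallskip
\emph{Uniqueness of drift and variance.} Use thickness for $\Gamma_i$. Every $g\in S_n\setminus E'$ equals $p\gamma q$ with $\Vert\gamma\Vert=n+C-\Vert p\Vert-\Vert q\Vert-j$ for some $j\ge0$. A given triple $(p,q,j)$ accounts for $\nu_n$-measure at most $\lambda^{C-\Vert p\Vert-\Vert q\Vert-j}$, and these bounds are summable. By dominated convergence, for every $x$,
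\[
\limsup_{n\to\infty}\nu_n\{g:\varphi(g)-\ell_in\ge x\sqrt n\}\le C\,\mc N_{\sigma_i}([x,\infty)).
\]
For any other index $i'$, the uniform measure on $\Gamma_{i'}\cap S_n$ is at most $C\nu_n$, for large $n$ divisible by the period. So it satisfies the same bound. Taking $x$ large gives $\ell_{i'}\le\ell_i$, and hence equality by symmetry. Comparing Gaussian tails then gives $\sigma_{i'}\le\sigma_i$, and again equality. Call the common values $\ell$ and $\sigma$.

Outside $\nu_n$-measure $O(1/n)$, we have $g=p\gamma q$ with $|p|+|q|=O(\log n)$, and $\gamma$ is conditionally uniform in a set $\Gamma_i\cap S_{n-|p|-|q|}$. The CLT for $\nu_n$ follows.

\smallskip
\emph{Zero variance.} Let $\psi=\varphi-\ell\Vert\cdot\Vert$. If $\psi$ is bounded on $\Gamma=\Gamma_1$, then $\sigma=0$. Conversely, suppose $\sigma=0$, so that $\Var\Phi_N=O(1)$. Consider the martingale $M_k=\E[\Phi_N\mid a_1,\dots,a_k]$. When $|W_k|\le N$, the word $Z_N$ is $W_k$ followed by an independent copy of $Z_{N-|W_k|}$. By almost additivity and Lemma \ref{L:moments},
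\[
M_k=\psi(W_k)+\ell N+O(1)\qquad\text{on }\{|W_k|\le N\}.
\]

By \eqref{E:dev}, we can fix $R$ such that $\lambda^{-n}\#\{g\in S_n:|\partial\varphi(g,\gamma)|>R\}\le u_\infty/2$ for all $n$ and all $\gamma\in\Gamma$. Suppose that some $\gamma\in\Gamma$, a product of $l$ elements of $\mc A_1$, has $|\psi(\gamma)|$ much larger than $R$ and the error above. Then $|M_{k+l}-M_k|\ge1$ whenever $|W_k|\le N-|\gamma|$, $|\partial\varphi(W_k,\gamma)|\le R$, and the next $l$ steps spell $\gamma$. Thus
\[
l\Var\Phi_N\ge\sum_k\E(M_{k+l}-M_k)^2\ge\lambda^{-|\gamma|}\sum_{n\in\theta\Z,\ 0\le n\le N-|\gamma|}(u_n-u_\infty/2).
\]
The right side tends to infinity with $N$, a contradiction.
\end{proof}

\section{The CLT for displacement and translation length}

We now assume the hypotheses of Theorem \ref{T:main}, and put $L_X=\max_{s\in S}d_X(o,so)$.

\subsection{Deviation inequalities}

\begin{lemma}\label{L:both}
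If $G$ is acylindrically hyperbolic, it contains three elements that are pairwise independent loxodromics on both $X$ and $Y$.
\end{lemma}

\begin{proof}
As in the proof of Lemma \ref{L:nonel}, there are $g_n\in G$ with $g_no\to\xi$ and $g_n^{-1}o\to\zeta$, where $\xi\notin F_1^{-1}\zeta$. For large $n$, all the elements $g_nz$ with $z\in F_1$ are loxodromic on $X$. By \eqref{E:lox}, one of them is also loxodromic on $Y$. Take three conjugates of it that are pairwise independent on $X$. No two of them have common nonzero powers, so they are independent on $Y$ as well.
\end{proof}

\begin{lemma}\label{L:loops}
There is a thick renewal structure in which every $\Gamma_i$ is nonelementary on $X$.
\end{lemma}

\begin{proof}
For a thick combing, use Corollary \ref{C:combing} and Lemma \ref{L:nonel}. Otherwise, let $\Gamma'$ be the semigroup generated by large powers of two elements from Lemma \ref{L:both}. It is nonelementary on $X$. By Lemma \ref{L:chain}, its elements are $(\kappa,C)$-progressive for some $\kappa\le\kappa_0$ and $C$. Apply Proposition \ref{P:thick} and Lemma \ref{L:nonel}.
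\end{proof}

\begin{proposition}\label{P:dev}
For all $x\in X$ and all $n,R$:
\begin{enumerate}
\item $\nu_n\{g:d_X(x,go)-d_X(x,o)\le cn\}\le Ce^{-cn}$;
\item $\nu_n\{g:(x,go)_o\ge R\}\le Ce^{-cR}$;
\item $\nu_n\{g:(g^{-1}o,go)_o> C\log n\}\le C/n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Use the structure of Lemma \ref{L:loops}. Fix $i$, and let $c_1$ be the constant of Theorem \ref{T:BMSS} for the walk on $\Gamma_i$. Put $k_0=\lfloor n/(4\E|a_1|)\rfloor$. For $n/2\le n'\le n$ and $x'\in X$,
\begin{multline*}
\lambda^{-n'}\#\{\gamma\in\Gamma_i\cap S_{n'}:d_X(x',\gamma o)-d_X(x',o)\le c_1k_0\}\\
\le\Prob(|W_{k_0}|\ge n/2)+\sum_{k>k_0}\Prob\big(d_X(x',W_ko)-d_X(x',o)\le c_1k\big)\le Ce^{-cn}.
\end{multline*}
For any $\eta>0$, outside an exponentially small set we have $g=p\gamma q$ with $|p|+|q|\le\eta n$. Take $x'=p^{-1}x$ and $\eta$ small.

(2) We may assume that $R$ is large. Put $k=\lfloor R/2L_X\rfloor$. If $n\le k$, the set is empty. Otherwise split $g=g_1g_2$ with $|g_1|=k$. The law of $(g_1,g_2)$ is at most $C\nu_k\otimes\nu_{n-k}$, and $\nu_k$ is symmetric. So by (1), outside measure $Ce^{-ck}$,
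\[
d_X(x,g_1o)\ge d_X(x,o)+ck\qquad\text{and}\qquad d_X(g_2o,g_1^{-1}o)\ge d_X(g_2o,o)+ck.
\]
These inequalities say that $2(x,g_1o)_o\le d_X(o,g_1o)-ck$ and $2(go,g_1o)_o\ge d_X(o,g_1o)+ck$. By hyperbolicity, $(x,go)_o\le(x,g_1o)_o+\delta\le L_Xk+\delta<R$.

(3) Split $g=g_1g_2$ in the middle. By (1) and (2), outside measure $C/n$ both halves move $o$ by at least $cn$, and both $(g_1^{-1}o,g_2o)_o$ and $(g_2^{-1}o,g_1o)_o$ are $O(\log n)$. Apply Lemma \ref{L:chain} to $g^{-1}o,\ g_2^{-1}o,\ o,\ g_1o,\ go$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}\textup{(1)} and \textup{(2)}]
For $\varphi(g)=d_X(o,go)$ we have $\partial\varphi(h,g)=-2(h^{-1}o,go)_o$. By Proposition \ref{P:dev}(2) and the symmetry of $\nu_n$, the function $\varphi$ is almost additive for every renewal structure. Theorem \ref{T:abstract} gives the CLT, and $\ell>0$ by Proposition \ref{P:dev}(1).

Outside measure $O(1/n)$, Proposition \ref{P:dev} allows us to apply Lemma \ref{L:chain} to the points $g^ko$ with $K=O(\log n)$. This gives $\tau_X(g)=d_X(o,go)+O(\log n)$, and (2) follows.
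\end{proof}

\subsection{Zero variance}

\begin{proof}[Proof of Theorem \ref{T:main}\textup{(3)}]
Let $\psi(g)=d_X(o,go)-\ell\Vert g\Vert$. If $\psi$ is bounded, then $\sigma=0$. Suppose conversely that $\sigma=0$. For a thick combing, $\psi$ is bounded on $G=B\Gamma_1B$ by Theorem \ref{T:abstract}.

Now let $G$ be acylindrically hyperbolic. The parameters $(\ell,\sigma)$ do not depend on the renewal structure. So Theorem \ref{T:abstract} and Proposition \ref{P:thick} give:
\begin{equation}\label{E:rigid}
\text{for all $\kappa$ and $C$, the function $\psi$ is bounded on the $(\kappa,C)$-progressive elements.}
\end{equation}

\emph{The action is proper.} Fix $R$. Take a set $\Omega$ in the shell of radius $j\ge D_0$, and $z\in F_0$, as in Lemma \ref{L:free}. Suppose that $\Omega$ contains $l\ge1$ elements $g$ with $d_X(o,go)\le R$. The products of $k$ of the corresponding elements $gz$ are distinct and have $Y$-length at least $kj$. They are progressive with constants independent of $k$. They move $o$ by at most $kR'$, where $R'=R+\max_{z\in F_0}d_X(o,zo)$. By \eqref{E:rigid}, their word length is at most $kR'/\ell+O(1)$.

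Letting $k\to\infty$ gives $j\le R'/\ell$ and $l\le\lambda^{R'/\ell}$. So only finitely many $g$ with $|g|_Y\ge D_0$ move $o$ by at most $R$. Multiplying by $z_0$ handles the other elements.

\smallskip
\emph{Upper bound.} Take $F$ from Lemma \ref{L:both}, with corresponding constants $\kappa_F,C_F$. From now on, $O(1)$ is independent of $g\in G$. Let $N\ge4\Vert g\Vert/\kappa_F$. Choose $f'\in F$ avoiding $g^{-1}$ in both spaces, and then $f\in F$ avoiding $gf'^N$ in both spaces. In both $X$ and $Y$, the displacement of $w=f^N\nf(g)f'^N$ is the sum of the displacements of its three factors, up to $O(1)$.

We claim that $w$ is $(\kappa_F/2,O(1))$-progressive. At times $t$ in the first two factors, $|w(t)|_Y\ge\kappa_Ft/2-O(1)$ by the choice of $N$. The last factor is a uniform quasigeodesic in $Y$, so at times $t$ in it,
\[
|w(t)|_Y\ge|w|_Y-d_Y(w(t),w)\ge|f^N|_Y+d_Y(f^Ng,w(t))-O(1)\ge\kappa_F(t-\Vert g\Vert)-O(1).
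\]
This is again at least $\kappa_Ft/2-O(1)$. The other end of $w$ is symmetric, which proves the claim.

By \eqref{E:rigid}, $\psi$ is $O(1)$ at $w$, $f^N$ and $f'^N$. Hence
\[
d_X(o,go)=\ell\big(\Vert w\Vert-\Vert f^N\Vert-\Vert f'^N\Vert\big)+O(1)\le\ell\Vert g\Vert+O(1).
\]
So $\psi$ is bounded above on $G$.

\smallskip
\emph{Lower bound.} Let $q=\nf(w)$. For any splitting $q=q_1q_2q_3$, the triangle inequality gives $\psi(w)\le\sum_j\psi(q_j)$. With the upper bound, this shows that $\psi=O(1)$ on all subwords of $q$. So the points $q(t)o$ form a uniform quasigeodesic in $X$. By the Morse lemma, it passes within $O(1)$ of $f^No$ and of $f^Ngo$. By properness, $q$ passes within word distance $O(1)$ of $f^N$ and of $f^Ng$. Thus $g$ or $g^{-1}$ differs from a subword of $q$ by bounded factors, and $\psi(g)=O(1)$.
\end{proof}

\section{Applications}\label{S:apps}

Write $\tau_S(g)=\lim\Vert g^k\Vert/k$.

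\begin{proof}[Proof of Theorem \ref{T:manifold}]
The group $\pi_1(M)$ acts properly and nonelementarily on real hyperbolic space $X$, so it is acylindrically hyperbolic \cite[Theorem 1.2]{Osin}. The length in question is $\tau_X(g)$, and Theorem \ref{T:main} applies. If $\sigma=0$, then $\pi_1(M)$ is word hyperbolic and $\tau_X=\ell\tau_S$. In a hyperbolic group, $\tau_S$ takes rational values with bounded denominators \cite[III.$\Gamma$.3.17]{BrH}. But the length spectrum of a nonelementary group of isometries of $X$ is not contained in a discrete subgroup of $\R$ \cite{Kim}.
\end{proof}

For the remaining applications we need spaces that are not hyperbolic. The next notion is modelled on the acylindrically intermediate spaces of \cite{MS}. Let $G$ be acylindrically hyperbolic, and let it act isometrically and metrically properly on a geodesic space $X$ with base point $o$. Call $X$ \emph{tame} if there are a map $\mk\colon X\to G$ and a constant $L'$ such that:
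\begin{itemize}
\item[(a)] $d_Y(\mk(go),g)\le L'$ and $d_Y(\mk(x),\mk(x'))\le L'(d_X(x,x')+1)$ for all $g,x,x'$;
\item[(b)] for each $\rho$, the distance $d_X(x,\mk(x)o)$ is bounded over all pairs $x,x'$ with $d_X(x,x')\le\rho$ and $d_Y(\mk(x),\mk(x'))\ge L'$.
\end{itemize}

\begin{proposition}\label{P:tame}
If $X$ is tame, then $\varphi(g)=d_X(o,go)$ and $\tau_X(g)$ satisfy the CLT with the same parameters, and $\ell>0$. If $\sigma=0$, then $\tau_X(h)=\ell\tau_S(h)$ for every $h$ that is loxodromic on $Y$.
\end{proposition}

\begin{proof}
We first show that, if $w_1w_2$ is $(\kappa,C)$-taut at its junction, then
\begin{equation}\label{E:tame}
|\partial\varphi(w_1,w_2)|=O_\kappa(C+1).
\end{equation}
It suffices to show that a geodesic $q$ of $X$ from $o$ to $wo$, where $w=w_1w_2$, passes within $O_\kappa(C+1)$ of $w_1o$. If $q$ is constant, then $|w|=O_\kappa(C+1)$ and this is clear. Otherwise, (a) and interpolation give a continuous path in $T$ with the same endpoints as $\pi w$, whose point at time $u$ is within a constant $r\ge L$ of $\pi\mk(q(u))$. Use it in place of $\pi q$ in the proof of Lemma \ref{L:pass}. Take $D\ge L'+2r+L$ as in Lemma \ref{L:meet} for this $r$, and take $\rho=3(1+L_X)D/\kappa$, with $L_X=\max_{s\in S}d_X(o,so)$.

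For a quick index $j$, let $x=q(e_q(j))$ and $x'=q(e_q(j+1))$. By (b), these points are at bounded distance from $\mk(x)o$ and $\mk(x')o$. By properness, $d_S(\mk(x),\mk(x'))$ is bounded. Lemma \ref{L:meet} then shows that $x$ is within some $R_0$ of the orbit of $w$ at time $e_w(j)$. So consecutive meetings satisfy $u'-u\le L_X(s'-s)+O(1)$. With our choice of $\rho$, this again gives \eqref{E:gaps}, and hence a meeting near the junction. This proves \eqref{E:tame}.

Take any thick structure from Section \ref{S:structure}. Its loops $h$ are uniformly progressive. Apply Corollary \ref{C:generic}, and Proposition \ref{P:dev}(2) for the action on $Y$. Outside $\nu_n$-measure $Ce^{-cR}$, the word $\nf(g)$ is $(\kappa_0,R)$-progressive, and $(h^{-1},g)_1$ and $(g^{-1},h)_1$ are at most $R$. By Lemma \ref{L:glue} and \eqref{E:tame}, $\varphi$ is almost additive. So it satisfies the CLT, and $\ell>0$ by (a) and Proposition \ref{P:dev}(1) for $Y$.

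Next let $R=C\log n$ with $C$ large. Outside measure $O(1/n)$, the word $w=\nf(g)$ is $(\kappa_0,R)$-progressive and $(g^{-1},g)_1\le R$. By Lemma \ref{L:chain}, for large $n$ we have $|g^j|_Y\ge\kappa_0nj/2$ and $(g^{-j},g)_1\le R+2\delta$ for all $j\ge1$. Put $j_0=\lceil8/\kappa_0\rceil$. A prefix or suffix of $w^j$ of length $t\ge j_0n$ then has $Y$-length at least $\kappa_0t/8$. Shorter ones are controlled by $j_0$ applications of Lemma \ref{L:glue}. So all the words $w^j$ are $(\kappa_0/8,O(R))$-progressive. Lemma \ref{L:glue} and \eqref{E:tame} now give $\varphi(g^{j+1})=\varphi(g^j)+\varphi(g)+O(R)$, uniformly in $j$. Hence $\tau_X(g)=\varphi(g)+O(\log n)$.

Finally, if $\sigma=0$, then \eqref{E:rigid} holds for $\varphi-\ell\Vert\cdot\Vert$, by Theorem \ref{T:abstract} and Proposition \ref{P:thick}. Apply it to the powers of $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:mcg}]
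The groups $\Mod(\Sigma)$ and $\Out(F_N)$ are acylindrically hyperbolic, and they act nonelementarily on the hyperbolic graphs in (1) and (3); see \cite{MM, BF, Osin}. They contain $\Z^2$, so they are not word hyperbolic. Thus (1) and (3) follow from Theorem \ref{T:main}.

For (2), let $X$ be Teichm\"uller space with the Teichm\"uller metric; see \cite{FM} for the standard facts used below. We show that $X$ is tame.

The stabilizer of a curve $\alpha$ centralizes the Dehn twist $t_\alpha$ and is not virtually cyclic. If it contained a loxodromic of $Y$, then $t_\alpha$ would be loxodromic too, and its centralizer would be virtually cyclic. So curve stabilizers are bounded in $Y$. Let $\alpha_1,\dots,\alpha_k$ represent the orbits of curves. The curve graph $\mc C$ has finitely many orbits of edges, so
\begin{equation}\label{E:curves}
d_Y(g,h)\le C\big(d_{\mc C}(g\alpha_i,h\alpha_j)+1\big)\qquad\text{for all } g,h,i,j.
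\end{equation}

For $x\in X$, let $\mk(x)$ minimize $d_X(x,go)$ among those $g$ for which some $g\alpha_i$ is a systole of $x$. The systole map $X\to\mc C$ is coarsely Lipschitz \cite{MM}, so \eqref{E:curves} gives (a).

Suppose that $d_X(x,x')\le\rho$ and that the systole of $x$ is short enough in terms of $\rho$. By Wolpert's inequality and the collar lemma, it is equal to or disjoint from every systole of $x'$. Then $d_Y(\mk(x),\mk(x'))<L'$, if $L'$ was chosen large. So in (b), the point $x$ lies in a thick part depending only on $\rho$. There $d_X(x,\mk(x)o)$ is bounded, by Mumford compactness. Hence $X$ is tame.

Outside measure $O(1/n)$, the element $g$ is loxodromic on $Y$, and so pseudo-Anosov by \eqref{E:curves}. Then $\tau_X(g)$ is the logarithm of its stretch factor, and Proposition \ref{P:tame} gives the CLT.

Suppose that $\sigma=0$. Let $\alpha$ be separating. By \eqref{E:lox}, there are $z_j\in F_1$ such that $h_j=t_\alpha^jz_j$ is loxodromic on $Y$. Since $\tau_X(t_\alpha)=0$, we have $\tau_X(h_j)\le d_X(o,h_jo)=o(j)$. On the other hand, $t_\alpha$ has positive stable commutator length \cite{EK}, so some homogeneous quasimorphism is nonzero on it \cite{Bavard}. This gives $\tau_S(h_j)\ge cj-C$, which contradicts $\tau_X(h_j)=\ell\tau_S(h_j)$.
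\end{proof}

\begin{proof}[Proof of Theorem \ref{T:qm}]
The Cayley graph for another finite generating set is tame, with $\mk(x)$ a vertex nearest to $x$. So the first claim follows from Proposition \ref{P:tame}.

A quasimorphism $\varphi$ is almost additive for every renewal structure, so Theorem \ref{T:abstract} applies. Since $\varphi(g^{-1})=-\varphi(g)+O(1)$ and $\nu_n$ is symmetric, $\ell=0$. If $\sigma=0$, then Proposition \ref{P:thick} shows that $\varphi$ is bounded on the powers of each loxodromic of $Y$. So the homogenization of $\varphi$ vanishes on these elements. By \eqref{E:lox}, $\varphi$ is bounded.
\end{proof}

\end{document}
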